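# Sublinear Time Bipartite Matching with a Quasi-Polynomial Saving in the Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The size of a maximum matching can be estimated to within $\varepsilon n$ in $n^{2-\gamma}$ time for some $\gamma=\gamma(\varepsilon)>0$ (Bhattacharya, Kiss and Saranurak), and $\gamma$ must tend to zero with $\varepsilon$ (Behnezhad, Roghani and Rubinstein). How fast it must do so is open. Known algorithms lose a constant factor of $\gamma$ in each of at least $\mathrm{poly}(1/\varepsilon)$ adaptive rounds, so their saving is exponentially small in $1/\varepsilon$.

We show that this exponential loss is unnecessary. For bipartite graphs we obtain $\gamma=2^{-\mathrm{polylog}(1/\varepsilon)}$, with additive error $\varepsilon n$ in the adjacency matrix model and ratio $1-\varepsilon$ in the adjacency list model. The same exponent follows for fractional matchings in general graphs, for earth mover's distance, and for dynamic matching size. The main step handles augmenting paths of length $1/\varepsilon$ with only $\mathrm{polylog}(1/\varepsilon)$ nested layers of oracles.

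## 1 Introduction

We study how quickly one can estimate the size $\mu(G)$ of a maximum matching in an $n$-vertex graph $G$. In the *adjacency list* model, a query returns the $i$-th neighbor of a chosen vertex. In the *adjacency matrix* model, it reveals whether a chosen pair is an edge. Reading the input can take $\Theta(n^2)$ queries in either model. The question is how much of the exponent can be saved at a given accuracy.

### 1.1 Known Bounds

A ratio of almost $1/2$ takes $\widetilde O(n)$ time [Beh21]. Behnezhad, Roghani and Rubinstein [BRR23a] proved that beating $2/3$ requires $n^{1.2-o(1)}$ list queries. They also reached almost $2/3$ in $n^{2-\Omega(1)}$ time (see also [BKS23a]), and slightly more on bipartite graphs.

Bhattacharya, Kiss and Saranurak [BKS23b] then achieved additive error $\varepsilon n$ in $n^{2-\gamma(\varepsilon)}$ time in the matrix model, for every fixed $\varepsilon>0$. Conversely, $\gamma(\varepsilon)$ must tend to $0$ in both models, even on bipartite graphs [BRR24, ABRR25]. What remains is the rate of decay.

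The algorithm of [BKS23b] makes $t$ adaptive calls to a weak matching oracle. Each call multiplies the exponent of the oracle's cost by a constant, so its saving is exponentially small in $t$. The boosting frameworks we know of need $t$ at least polynomial in $1/\varepsilon$ (see, e.g., [MS25]). To our knowledge, no saving better than $2^{-\mathrm{poly}(1/\varepsilon)}$ was known, even for bipartite graphs.

### 1.2 Our Results

> **Theorem 1.1.** For every fixed $\varepsilon>0$ there is $\gamma=2^{-\log^{O(1)}(1/\varepsilon)}$ such that, in $O_\varepsilon(n^{2-\gamma})$ time and with high probability, one can compute for any bipartite graph $G$
>
> - a $(1-\varepsilon)$-approximation of $\mu(G)$ in the adjacency list model, and
> - a $(1,\varepsilon n)$-approximation of $\mu(G)$ in the adjacency matrix model.
>
> On general graphs, the same guarantees hold for the fractional matching number.

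The theorem is unconditional and bounds running time as well as queries. The degree of the polylogarithm is a large absolute constant, and the factor hidden by $O_\varepsilon$ is very large; we have optimized neither. We do not obtain $\gamma=\mathrm{poly}(\varepsilon)$, and we do not treat integral matchings in non-bipartite graphs.

### 1.3 Further Related Works and Implications

**Earth mover's distance.** Beretta and Rubinstein [BR24] estimate optimal transport costs in $n^{2-\Omega_\varepsilon(1)}$ time, building on [BKS23b]. Our exponent carries over.

**Corollary 1.2.** Given samples from two distributions on $n$ points and query access to costs in $[0,1]$, the optimal transport cost can be estimated within $\varepsilon$, with probability $0.9$, in $O_\varepsilon(n^{2-\gamma})$ time, where $\gamma=2^{-\log^{O(1)}(1/\varepsilon)}$.

**Dynamic algorithms.** Rerunning the estimator every $\Theta(\varepsilon n)$ updates, as in [BKS23b], gives the following.

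**Corollary 1.3.** The maximum matching size of a fully dynamic bipartite graph can be maintained within $\varepsilon n$ in $O_\varepsilon(n^{1-\gamma})$ amortized update time, where $\gamma=2^{-\log^{O(1)}(1/\varepsilon)}$.

**Bounded degree.** On bipartite graphs of maximum degree $\Delta$, the query complexity is $\Delta^{\Theta(1/\varepsilon)}$ in a wide range of parameters [BRR23b, CR26]. This is sublinear only when $\Delta\le n^{O(\varepsilon)}$.

## 2 Our Techniques

**Why the saving was exponentially small.** A sublinear algorithm keeps its matching behind an oracle. Suppose membership in a set $A$ costs $Q$ neighborhood queries. We can afford to evaluate it at fewer than $n/Q$ vertices, which locates the edges inside $A$ only up to a subgraph of degree about $Q$. Searching that subgraph costs a power of $Q$. We call this increase one *level*. The saving $\gamma$ is exponentially small in the number of levels, and following an augmenting path of length $k\approx1/\varepsilon$ spends a level per edge. We use $\mathrm{polylog}(k)$ levels in total.

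**A descending chain of cuts.** If the edges found so far contain few augmenting paths, a small cut separates the free vertices on the two sides. We build a chain of such cuts at *decreasing* levels, each respecting the edges found by the later ones. Sampling a cut identifies explicit vertices on either side of it, which become extra terminals for the next cut. On any path of $G$, these terminals delimit nested subpaths. If the subpaths halve in length, we recurse. Otherwise they lose only short pieces at their ends.

**Shrinking.** Recursion applies to these short pieces. We maintain a set that meets the path, initially all vertices. Either its vertices can send flow to the end of the piece, so that few of them lie on the source side of a small cut, or a much smaller set separates them from that end and replaces them. The terminals here are explicit, so these calls start at a low level however high the chain sits. This is why levels add, rather than multiply, over the $\log k$ length scales.

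**Avoiding a loss at every scale.** As described, each scale would lose a polylogarithmic factor in the approximation. We therefore make each cut a calibrated fractional prediction of the previous one, and remove a thin slice from its top and bottom. The slices and the remainder divide the original cost among the recursive calls without loss. Calibration also lets us charge many pieces of one path to the same cost.

**Borrowed ideas.** Sampling an implicit set to sparsify the graph comes from [BRR23a, BKS23b]; our version is a graph container lemma in the spirit of [KW82]. Lemma 4.5 uses Polyak's switching subgradient method [Pol67], and its tests follow the boosting view of multicalibration [TTV09, HKRR18]. Claim 5.4 adapts Doob's maximal inequality.

## 3 Preliminaries

**Notation.** An $(\alpha,\beta)$-approximation is a number between $\alpha\mu(G)-\beta$ and $\mu(G)$. For $f,g:V\to\mathbb R$, write $f(S)=\sum_{v\in S}f(v)$, $|f|=f(V)$ and $\langle f,g\rangle=|fg|$. The notation $O(\cdot)$ hides absolute constants. The notation $\widetilde O(\cdot)$ hides constants and powers of $\log n$ that may depend on $\varepsilon$.

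**Problem definition.** A *row query* returns all neighbors of a vertex. It takes $O(n)$ time in either model, and we charge $n$ for it. The bipartite double cover of a graph has matching number twice the graph's fractional matching number, which equals $\mu$ for bipartite graphs. So we assume that $G=(V,E)$ is bipartite with known sides $L,R$.

We use Chernoff bounds, König's theorem, and three known results.

**Proposition 3.1** ([YYI09]). On a graph with $n'$ vertices and $m'$ edges, the recursive membership oracle for the greedy maximal independent set makes at most $1+m'/n'$ calls in expectation, over a random order and a random starting vertex.

**Proposition 3.2** ([LRY17]). For fixed $\eta>0$, a local algorithm answers mate queries in $\mathrm{poly}(\Delta,\log n)$ time on graphs of maximum degree $\Delta$. With high probability, its answers describe one $(1-\eta)$-approximate maximum matching.

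**Proposition 3.3** ([Zin03]). Let $x_1\in[0,1]^V$, and let $x_{k+1}$ be $x_k-\eta g_k$ clipped to $[0,1]^V$, where $\|g_k\|_\infty\le2$. Then $\sum_{k\le T}\langle g_k,x_k-y\rangle\le n/(2\eta)+2\eta Tn$ for every $y\in[0,1]^V$.

## 4 Local Tools

### 4.1 Levels

Let $\Lambda=\lceil\log_2(1/\varepsilon)\rceil$. We may assume that $\Lambda$ exceeds a large absolute constant. Put
$$q=\Lambda^2,\qquad \tau=2^{-q},\qquad Q_\ell=n^{\gamma B^\ell},$$
where $B=\Theta(\tau^{-6})$ is large enough for Lemma 4.5. Section 6 chooses $\gamma$ so that $Q_\ell\le\sqrt n$ for all levels used.

**Definition 4.1.** A function on $V$, or a vertex set, has *level* $\ell$ if an oracle evaluates it in $\widetilde O(nQ_\ell)$ time. A subgraph of $G$ has level $\ell$ if its maximum degree is $\widetilde O(Q_\ell)$ and an oracle lists the neighbors of a vertex in that time. Stored arrays are *explicit* and have level $0$.

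Combining $O_\varepsilon(1)$ objects of level $\ell$ pointwise, or by union, preserves the level. Sums of bounded functions are estimated within $o(n)$ by sampling, in $\widetilde O(n^{3/2})$ time. Oracles draw random bits lazily and store them, so their answers are consistent. Altogether we make $O_\varepsilon(1)$ subroutine calls. Each uses fresh randomness and fails with probability $o(1)$, and we condition on no failure.

**Lemma 4.2.** For a graph $\Gamma$ on $V$ of maximum degree $\Delta$, there are oracles for a matching $M'$ and a vertex cover $W$ with $|W|\le2|M'|+o(n)$. Each query takes $\widetilde O(\Delta^{O(1)}n^\gamma)$ steps and neighbor listings.

*Proof.* Run the oracle of Proposition 3.1 on the line graph, aborting after $\Delta^2n^\gamma$ calls, as in [LRY17]. Without aborting, the expected number of calls summed over all edges is at most $2n\Delta^2$. By Markov's inequality, only $o(n)$ edges abort, with probability $1-o(1)$. Let $M'$ consist of the greedy edges that do not abort. Let $W$ contain the endpoints of $M'$ and of all aborted edges. ∎

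### 4.2 Containers

**Lemma 4.3.** Given a set $A$ of level $\ell$, we can compute in $\widetilde O(n^{2-\gamma})$ time an explicit set $F$ and a level-$0$ graph $\Gamma^\circ$ such that $G-F$ has level $\ell+1$ and
$$|F\cap A|\le64\,\mu(\Gamma^\circ[A])+2\tau n.$$

*Proof.* Let $D=Q_\ell n^\gamma$. Initially every vertex is active and every edge has weight $x_e=1/n$. The *load* of any vertex is the weight of its edges to $A$.

In each round, sample vertices with probability $\log^2 n/D$, and query their rows and their membership in $A$. This estimates all loads. Freeze each active vertex whose estimate is at least $2$. Then double the weights of edges between active vertices, unless this would exceed $1/D$, in which case stop. The weights are determined by the stored freezing times. There are $O(\log n)$ rounds, each taking $\widetilde O(n^2Q_\ell/D)$ time.

By Chernoff bounds, each estimate errs by at most $1/2$ plus a quarter of the load. So frozen vertices have load at least $1$, and all loads are at most $8$. Vertices in the final active set $U$ have load at most $4$, and thus at most $8D$ neighbors in $A\cap U$. Therefore
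$$\sum_{v\in A\cap U}\deg_{G[U]}(v)\le8Dn.$$
Estimate degrees in $G[U]$ with one more sample. Let $F$ consist of the frozen vertices and those of estimated degree at least $16D/\tau$. The latter have degree at least $8D/\tau$, so at most $\tau n$ of them lie in $A$. The graph $G-F$ has maximum degree at most $32D/\tau$, and so has level $\ell+1$.

To define $\Gamma^\circ$, keep each edge with probability $x_e\log^2n$, and then delete vertices with more than $2\log^3n$ kept edges. This graph has level $0$.

Suppose $f$ vertices of $A$ are frozen. Then $G[A]$ has weight at least $f/2$. Its kept edges number at least $(f/4)\log^2n-o(n)$ and have maximum degree at most $16\log^2n$. The total incident weight summed over $A$ equals the sum of all loads, which is at most $8n$. So at most $8n/\log n$ vertices of $A$ have incident weight above $\log n$, and with high probability no other vertex of $A$ is deleted. A bipartite graph with $e$ edges and maximum degree $\Delta$ has a matching of size at least $e/\Delta$. Hence $\mu(\Gamma^\circ[A])\ge f/64-o(n)$. ∎

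### 4.3 Fitting a Fractional Cut

Fix a matching $M$ of level $\ell_M$. The *residual digraph* has an *edge arc* $u\to v$ for every edge with $u\in L$, $v\in R$. It also has a *matching arc* $v\to u$ for every such edge in $M$. A *path* is a simple directed path in this digraph, and $|P|$ is its number of vertices.

A *label* is a function $\pi:V\to[0,1]$. It *violates* an edge if it decreases along the edge arc. It is *closed* under a graph if it violates none of its edges. It is *nearly closed* if a *defect set* of at most $4\tau n$ vertices touches all violated edges. Nondecreasing functions of $\pi$ inherit its defect set.

Let $\partial\pi(v)=(\pi(v)-\pi(u))_+$ if $v\to u$ is a matching arc, and $\partial\pi(v)=0$ if no matching arc leaves $v$. An *instance* is a pair of source and sink weights $a,b:V\to[0,1]$. Define
$$c_{a,b}(\pi)=|\partial\pi|+\langle a,1-\pi\rangle+\langle b,\pi\rangle .$$
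Let $\mathrm{opt}_H(a,b)$ be the minimum cost of a label closed under $H$.

**Observation 4.4.** If $d$ vertices touch all edges of $H$ violated by $\pi$, then $\mathrm{opt}_H(a,b)\le c_{a,b}(\pi)+2d$.

Indeed, reset the label to $0$ on those vertices in $L$ and to $1$ on those in $R$.

The next lemma finds a label that respects edges discovered only after the label has been proposed.

**Lemma 4.5 (Fit).** Suppose we are given an instance of level $\ell\ge\ell_M$ with cost $c$, an optional *target* label $\theta$ of any level, and a procedure called the *continuation*. Given a label $\pi$ of level $\ell+1$, the continuation returns a graph $\Gamma$ of level $\ell$. If there is a target, it may also return $O_\varepsilon(1)$ *tests* $f:V\to[0,1]$, each evaluated by $O_\varepsilon(1)$ calls to $\pi$ and to level-$\ell$ oracles.

A procedure Fit runs the continuation $O(\tau^{-6})$ times. It returns a graph $H$ of level $\ell+1$ and degree $O(\tau^{-6})$, contained in the union of the graphs $\Gamma$. If there is no target, or if $\theta$ is nearly closed under $H$, it also selects a run whose label $\pi$ satisfies:

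1. $\pi$ is nearly closed under that run's $\Gamma$, with a defect set of level $\ell+1$.
2. $|\langle f,\pi-\theta\rangle|=O(\tau n)$ for each test $f$ of that run.
3. $c(\pi)\le\mathrm{opt}_H+O(\tau n)$ without a target, and $c(\pi)\le c(\theta)+O(\tau n)$ with one.

The oracles produced by Fit never call $\theta$.

*Proof.* Apply Proposition 3.3 with $x_1=0$, $\eta=\tau^3/8$ and $16\tau^{-6}$ iterations.

In iteration $k$, consider the sets $U_s=\{v:(x_k(v)-s)\bmod\tau<\tau^2\}$ for $s\in\{0,\tau^2,\dots,\tau-\tau^2\}$. They partition $V$, so we can find one of size at most $\tau n+o(n)$. Obtain $\pi_k$ by rounding $x_k$ down to $s+\tau\mathbb Z$ and replacing negative values by $0$. Run the continuation on $\pi_k$. Apply Lemma 4.2 to the edges of $\Gamma$ along which $x_k$ drops by more than $\tau^2$, obtaining $M'$ and $W$. Every edge of $\Gamma$ violated by $\pi_k$ touches $W\cup U_s$. Now use the first applicable case.

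- If the estimate of $|M'|$ is at least $\tau n$, add $M'$ to $H$. Let $g_k$ be $+1$ on its endpoints in $L$, $-1$ on those in $R$, and $0$ elsewhere.
- If some test has estimated $|\langle f,\pi_k-\theta\rangle|\ge7\tau n$, let $g_k=\pm f$, with the sign of this inner product.
- Otherwise *accept* the iteration, and let $g_k$ be a subgradient of $c$ at $x_k$.

Accepted iterations satisfy properties 1 and 2. Select the one with the least estimated cost.

Without a target, let $y$ attain $\mathrm{opt}_H$. With a target, let $y$ be $\theta$ repaired as in Observation 4.4, so that $\|y-\theta\|_1\le4\tau n$. In the first case above, $\langle g_k,x_k-y\rangle\ge\tau^3n-o(n)$. In the second, it is at least $2\tau n-o(n)$. By Proposition 3.3, some iteration has $\langle g_k,x_k-y\rangle\le\tau^3n/2$. That iteration is accepted, and convexity gives $c(\pi_k)\le c(y)+O(\tau n)$. This proves property 3.

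Finally, evaluating $x_{k+1}$ takes $Q_\ell^{O(1)}$ calls to $x_k$ and to level-$\ell$ oracles. So all oracles take time $nQ_\ell^{O(\tau^{-6})}\le nQ_{\ell+1}$. The target is evaluated only when estimating tests. ∎

## 5 Covering All Short Paths

A *cover* of an instance $(a,b)$ is a triple $C=(z,\varphi,\psi)$ of nonnegative functions on $V$. Its *size* and its *value* on a path $P$ are
$$\|C\|=|z|+\langle a,\varphi\rangle+\langle b,\psi\rangle,\qquad C[P]=\varphi(\mathrm{first}(P))+z(P)+\psi(\mathrm{last}(P)).$$
We identify a function $z$ with the cover $(z,0,0)$. The following parameters are all $\Lambda^{O(1)}$:
$$r^*=\Lambda+3,\quad w=2q+1,\quad K=\Lambda^5,\quad J_1=64K,\quad N_1=16qJ_1^2,\quad J_2=64KN_1w,$$
$$N_2=16qwJ_2^2,\quad m=N_1N_2w+1,\quad T=16m\Lambda,\quad h=2mTr^*.$$
Put $\delta=1/(8m)$, $s_0=\ell_M$, and $s_r=s_{r-1}+q(J_1+J_2)(h+1)$.

**Lemma 5.1.** For $0\le r\le r^*$ there is a procedure $\mathrm{Cover}_r$ with the following guarantee. Given an instance of level $\ell\ge s_r$, it takes $\widetilde O(n^{2-\gamma})$ time and returns a cover $C$ and a graph $H$ of degree $O_\varepsilon(1)$, both of level $\ell+h$. They satisfy
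$$C[P]\ge\tfrac12\ \text{ for every path with }|P|\le2^r,\qquad \|C\|\le K\,\mathrm{opt}_H(a,b)+e_rn,$$
where $e_r=\Lambda^{O(r)}\tau$.

The paths here may use any edges of $G$, whereas the size bound involves only the sparse graph $H$.

For $r=0$, return $H=\emptyset$ and $C=(0,\mathbf 1[a\le b],\mathbf 1[a>b])$. Its size is $\sum_v\min(a(v),b(v))\le\mathrm{opt}_H$.

For $r\ge1$, we define $\mathrm{Cover}_{r,i}$ for $0\le i\le T$, with $\mathrm{Cover}_{r,0}=\mathrm{Cover}_{r-1}$ and $\mathrm{Cover}_r=\mathrm{Cover}_{r,T}$. Write $\nu=(r-1)T+i$ and $u_r=(1-e^{-\Lambda})^r$. We prove three invariants by induction.

- **(I1)** The outputs have level $\ell+2m\nu$.
- **(I2)** $\|C\|\le(1+13w\delta\nu)\,\mathrm{opt}_H+e_{r,i}n$, where $e_{r,0}=e_{r-1}$ and $e_{r,i}\le e_{r,i-1}+\Lambda^{O(1)}(\tau+e_{r-1})$.
- **(I3)** $C[P]\ge u_{r-1}$ if $|P|\le2^{r-1}$, and $C[P]\ge u_{r-1}(1-(1-\delta/2)^i)$ if $|P|\le2^r$.

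These imply the lemma. Indeed, $\delta T=2\Lambda$, so $1+13w\delta\nu\le K$ and $(1-\delta/2)^T\le e^{-\Lambda}$. Also $u_r\ge1/2$.

### 5.1 The Shrinking Step

**Lemma 5.2 (Shrink).** Let $t:V\to[0,1]$ have level $\ell\ge s_{r-1}$, let $Y$ be explicit, and let $J$ be a positive integer. A procedure $\mathrm{Shrink}(t,Y,J)$ returns functions $0\le\rho\le t$ and $t':V\to[0,1]$ and a graph $H$, all of level $\ell+J(h+1)$, such that:

1. $|t'|\le16K|t|/J+O(K\tau+e_{r-1})n$.
2. If $P$ ends in $Y$, $|P|\le2^{r-1}$, and $(t-\rho)(P)\ge1/4$, then $t'(P)\ge1$.
3. Every $\chi$ nearly closed under $H$ satisfies $\langle\rho,\chi\rangle\le J^2\big(c_{0,\mathbf 1_Y}(\chi)+O(\tau n)\big)$.

*Proof.* Start with $t^0=t$. For $k=0,\dots,J-1$, let $(C_k,H_k)=\mathrm{Cover}_{r-1}(t^k,\mathbf 1_Y)$. Obtain $\sigma_k$ by running Fit on $(t^k/J,\mathbf 1_Y)$, with no target and a continuation that always returns $H_k$. Set $t^{k+1}=t^k\sigma_k$. Each round uses $h+1$ levels.

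Choose $k$ with $|t^k-t^{k+1}|\le|t|/J+o(n)$. Writing $C_k=(z,\varphi,\psi)$, return
$$\rho=t-t^k,\qquad t'=\min\{1,\,8(z+t^k\varphi+\mathbf 1_Y\psi)\},\qquad H=H_0\cup\dots\cup H_{J-1}.$$

For property 1, comparison with the zero label gives $c_{t^k/J,\mathbf 1_Y}(\sigma_k)\le|t|/J+O(\tau n)$. By the choice of $k$, we get $c_{t^k,\mathbf 1_Y}(\sigma_k)\le2|t|/J+O(\tau n)$. Now apply Observation 4.4, Lemma 5.1, and $|t'|\le8\|C_k\|$.

For property 2, every suffix of $P$ has value at least $1/2$. So $\varphi(v)+z(P)+\psi(\mathrm{last}(P))\ge1/2$ for all $v\in P$. Average this over $v$ with weights $t^k(v)/t^k(P)$, and use $t^k(P)\ge1/4$.

For property 3, fix any round $k$ and compare $\sigma_k$ with $\chi'=\min(1,\sigma_k+\chi)$. The two defect sets touch all edges of $H_k$ violated by $\chi'$. Moreover, $\partial\chi'\le\partial\sigma_k+\partial\chi$ and $1-\chi'\le(1-\sigma_k)(1-\chi)$. Near-optimality of $\sigma_k$ therefore gives
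$$\langle t^k-t^{k+1},\chi\rangle/J\le c_{0,\mathbf 1_Y}(\chi)+O(\tau n).$$
Sum over the rounds. ∎

Our definitions are symmetric under reversing all arcs and exchanging $L\leftrightarrow R$, $a\leftrightarrow b$ and $\pi\leftrightarrow1-\pi$. So Shrink has a *mirror image*, for paths that start in an explicit set $X$.

### 5.2 The Algorithm

**Anchors.** For sets $X,Y$, the *instance with anchors* $(X,Y)$ is $(\max(a,\mathbf 1_X),\max(b,\mathbf 1_Y))$. We regard a cover $(z,\varphi,\psi)$ of it as the cover
$$(z+\varphi\mathbf 1_X+\psi\mathbf 1_Y,\ \varphi\mathbf 1_{V\setminus X},\ \psi\mathbf 1_{V\setminus Y})$$
of $(a,b)$, which has the same size. A subpath of $P$ is *anchored* if it starts in $X$ or at $\mathrm{first}(P)$, and ends in $Y$ or at $\mathrm{last}(P)$. The new cover's value on $P$ is at least the old cover's value on any anchored subpath.

**The chain.** For $i\ge1$, $\mathrm{Cover}_{r,i}$ runs $m$ nested steps. Let $X_0=Y_0=\emptyset$, and let $c_j$ be the cost with anchors $(X_j,Y_j)$.

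Step $j$ runs Fit with cost $c_{j-1}$ and target $\pi_{j-1}$; step $1$ has no target. Call the graph it returns $H_j$. Given a proposed label $p_j$, its continuation does the following.

1. Write $p_j=\delta\,\mathrm{lo}_j+(1-2\delta)\pi_j+\delta\,\mathrm{hi}_j$, where $\mathrm{lo}_j=\min(p_j,\delta)/\delta$ and $\mathrm{hi}_j=(p_j-1+\delta)_+/\delta$. All three parts are labels and are nondecreasing functions of $p_j$.
2. Apply Lemma 4.3 to $\{u\in L:p_j(u)\ge\alpha\}\cup\{v\in R:p_j(v)<\alpha\}$. Do so for $\alpha=\delta$, obtaining $F_j^-$, and for $\alpha=1-\delta$, obtaining $F_j^+$. Set
$$X_j=X_{j-1}\cup(F_j^+\cap R),\qquad Y_j=Y_{j-1}\cup(F_j^-\cap L),\qquad \Gamma_j=(G-F_j^-)\cup(G-F_j^+).$$
3. Call $\mathrm{Cover}_{r,i-1}$ on two *children*. The *low child* has anchors $(X_{j-1}\cup(F_j^-\cap R),\,Y_{j-1})$. The *high child* has anchors $(X_{j-1},\,Y_{j-1}\cup(F_j^+\cap L))$.
4. If $j<m$, run step $j+1$. If $j=m$, call $\mathrm{Cover}_{r,i-1}$ on the *last child*, with anchors $(X_m,Y_m)$, and run the side process below.

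The continuation returns the union of the following graphs:

- the two graphs $\Gamma^\circ$ from item 2, and the graphs returned by its children;
- if $j<m$, the graph $H_{j+1}$ and, if step $j+1$ selected a run, that run's $\Gamma_{j+1}$ and the graph its continuation returned;
- if $j=m$, the graphs returned by all Shrink calls of the side process.

It also returns the tests for step $j$ defined below, taken from the selected deeper runs if these exist.

**The side process.** Divide the indices $1,\dots,m-1$ into $N_2$ consecutive *groups*, each made of $N_1$ *windows* of $w$ consecutive indices. For a group $[j_0,j_1)$, start with $t_0\equiv1$. In *stage* $k=0,\dots,q-1$, compute
$$(\rho,t')=\mathrm{Shrink}(t_k,Y_{j_1},J_1),\qquad(\rho_j,t_j')=\mathrm{Shrink}(\rho,Y_j,J_2)\quad\text{for each }j\in[j_0,j_1),$$
$$t_{k+1}=\min\Big\{1,\ t'+\sum_jt_j'\Big\},\qquad Z_k=\max_j\ \rho_j\,\mathbf 1[\pi_j\ge1/3].$$
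Let $\hat\rho_j=\max_{j_0\le j'\le j}\rho_{j'}$, with $\hat\rho_{j_0-1}=0$, and let $\Delta_j=\hat\rho_j-\hat\rho_{j-1}$. Let $j^*(v)$ be the largest $j\in[j_0,j_1)$ with $\pi_j(v)\ge1/3$, or $-\infty$ if there is none. This stage contributes the following tests to each step $j\in(j_0,j_1]$:
$$\hat\rho_{j-1}\mathbf 1[j^*\ge j],\qquad\text{and}\qquad\Delta_{j'}\ \text{ for }j_0\le j'<j.\tag{1}$$
Run the mirror image as well, using $X_j$ and $1-\pi_j$. It produces $\bar t_q$, $\bar Z_k$ and its own tests.

**The output.** Step 1 always selects a run. In that run $\pi_1$ is nearly closed under $H_2$, so step 2 selects a run, and so on. From now on, all objects refer to these selected runs.

Let $D_j$ be the defect set of $p_j$. Let $C_j=(\partial\pi_j+\mathbf 1_{D_j},\,1-\pi_j,\,\pi_j)$, a cover with anchors $(X_j,Y_j)$. Each group has the *side cover*
$$S=\frac8{N_1}\sum_{j_0\le j<j_1}C_j+\frac2{N_1}\sum_{k<q}(Z_k+\bar Z_k)+t_q+\bar t_q.$$
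Put $\omega_j=(1-2\delta)^j\ge3/4$. Give each child created in item 3 of step $j$ the weight $\omega_{j-1}\delta$, and give the last child the weight $\omega_m$. These weights sum to $1$.

The output cover $C$ is the weighted sum of the children's covers, plus $\delta$ times the average of $S$ over the groups. The output graph is $H=H_1$.

### 5.3 Analysis of Running Time

The side process starts from the constant function and explicit anchors. So its Shrink calls can start at level $s_{r-1}$, *whatever the level of $(a,b)$*. Each stage uses $(J_1+J_2)(h+1)$ levels, so all their outputs have level $s_r\le\ell$.

The children's instances have level $\ell$. By induction, their outputs have level $\ell'=\ell+2m(\nu-1)$.

Run step $j$ with level parameter $\ell_j=\ell'+2(m-j)$. Then $p_j$ and $H_j$ have level $\ell_j+1$, and $\Gamma_j$ has level $\ell_j+2=\ell_{j-1}$. So the continuation of step $j$ returns a graph of level $\ell_j$. Its tests (1) call only $\pi_j,\dots,\pi_m$ and outputs of Shrink. The hypotheses of Lemma 4.5 thus hold, and the final outputs have level $\ell'+2m$. This proves (I1).

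The number of subroutine calls depends only on $\varepsilon$. Hence the total time is $\widetilde O(n^{2-\gamma})$.

### 5.4 Analysis of the Size of the Cover

Let $\beta_j=\omega_{j-1}\delta\,\big(c_{j-1}(\mathrm{lo}_j)+c_{j-1}(\mathrm{hi}_j)\big)$. Associate the labels $\mathrm{lo}_j$, $\mathrm{hi}_j$ and $\pi_m$ with the low, high and last children, respectively.

**Claim 5.3.** For some $c^*=\mathrm{opt}_H(a,b)+O(m\tau n)$, every $j$ satisfies $\beta_1+\dots+\beta_j+\omega_jc_j(\pi_j)\le c^*$. Moreover, the weighted sum of the costs of the children's labels, each in its child's instance, is at most $c^*$.

*Proof.* Let $A$ be either set in item 2. Every edge of $G[A]$ is violated by $p_j$, and $p_j$ is nearly closed under the corresponding $\Gamma^\circ$. So $\mu(\Gamma^\circ[A])\le4\tau n$, and Lemma 4.3 gives $|F\cap A|=O(\tau n)$. Thus, with $O(\tau n)$ exceptions,
$$\pi_j=0\text{ on }F_j^-\cap L,\quad \mathrm{lo}_j=1\text{ on }F_j^-\cap R,\quad \mathrm{hi}_j=0\text{ on }F_j^+\cap L,\quad \pi_j=1\text{ on }F_j^+\cap R.$$
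Adding the new anchors therefore raises each label's cost by $O(\tau n)$.

The three parts of $p_j$ are nondecreasing functions of it, so their drops along any arc add up to the drop of $p_j$. Hence
$$\omega_{j-1}c_{j-1}(p_j)=\beta_j+\omega_jc_{j-1}(\pi_j).$$
Lemma 4.5 gives $c_0(p_1)\le\mathrm{opt}_H+O(\tau n)$ and $c_j(p_{j+1})\le c_j(\pi_j)+O(\tau n)$. Summing over the steps proves the claim. ∎

**Claim 5.4.** For each group $[j_0,j_1)$ and each stage $k$,
$$|Z_k|\le4J_1^2c^*+4N_1wJ_2^2\sum_{j_0<j\le j_1}\beta_j+\Lambda^{O(1)}\tau n.$$
The same bound holds for $\bar Z_k$.

*Proof.* Put $x_j=\omega_j\pi_j$ and $y_j=\omega_{j-1}\delta(\mathrm{lo}_j+\mathrm{hi}_j)\ge0$, so that $\omega_{j-1}p_j=x_j+y_j$. For every test $f$ of step $j$, Lemma 4.5 gives
$$\langle f,x_{j-1}\rangle=\langle f,x_j+y_j\rangle\pm O(\tau n).\tag{2}$$
If $j^*(v)=-\infty$, then $Z_k(v)=0$. At any other vertex $x_{j^*}\ge1/4$, and telescoping gives
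$$\tfrac14Z_k\le\hat\rho_{j^*}x_{j^*}=\sum_{j=j_0}^{j^*}\Delta_jx_j-\sum_{j=j_0+1}^{j^*}\hat\rho_{j-1}(x_{j-1}-x_j).$$
Sum over the vertices. By (2) for the first test in (1), the subtracted sum totals at least $-O(m\tau n)$.

Next apply (2) with the test $\Delta_j$ at every step $j'\in(j,j_1]$. Since $\Delta_j\le\rho_j$ and $\sum_j\Delta_j\le\rho$, we obtain
$$\tfrac14|Z_k|\le\langle\rho,x_{j_1}\rangle+\sum_{j_0\le j<j'\le j_1}\langle\rho_j,y_{j'}\rangle+O(m^2\tau n).$$
All labels of the chain are nearly closed under the Shrink graphs. So Lemma 5.2(3) and Claim 5.3 give $\langle\rho,x_{j_1}\rangle\le J_1^2(c^*+O(\tau n))$. Because $Y_j\subseteq Y_{j'-1}$, Lemma 5.2(3) also gives $\langle\rho_j,y_{j'}\rangle\le J_2^2(\beta_{j'}+O(\tau n))$. There are $N_1w$ choices of $j$, and the bound follows. The mirror image is symmetric. ∎

*Proof of (I2).* We bound the terms of $S$, averaged over the groups.

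- Each $C_j$ has size at most $\frac43c^*+4\tau n$. So the first term has size at most $11wc^*+O(w\tau n)$.
- By Claim 5.3, the sum of the $\beta_j$ in Claim 5.4 averages at most $c^*/N_2$. So the second term has average size at most
$$\big(16qJ_1^2/N_1+16qwJ_2^2/N_2\big)c^*+\Lambda^{O(1)}\tau n=2c^*+\Lambda^{O(1)}\tau n.$$
- Lemma 5.2(1) gives $|t_{k+1}|\le|t_k|/2+\Lambda^{O(1)}(\tau+e_{r-1})n$. Since $2^{-q}=\tau$, both $|t_q|$ and $|\bar t_q|$ are at most $\Lambda^{O(1)}(\tau+e_{r-1})n$.

The average side cover thus has size at most $13wc^*+\Lambda^{O(1)}(\tau+e_{r-1})n$.

Each child's label is nearly closed under the graph returned by that child. By induction, Observation 4.4 and Claim 5.3, the children contribute at most
$$(1+13w\delta(\nu-1))\,(c^*+8\tau n)+e_{r,i-1}n.$$
Adding $\delta$ times the side bound proves (I2). ∎

### 5.5 Analysis of the Value on a Path

Fix a path $P$ with $|P|\le2^r$, and let $P_0=P$. To form $P_j$, first cut $P_{j-1}$ off after its first vertex in $Y_j$, if there is one. Then discard everything before the last remaining vertex in $X_j$, if there is one. The subpaths $P_j$ are nested, and $P_j$ is anchored for $(X_j,Y_j)$. No arc of $P_j$ leaves a vertex of $Y_j$ or enters a vertex of $X_j$.

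An edge arc $u\to v$ of $P_j$ is *splitting* if $u\in F_j^+$ and $v\in F_j^-$. Every edge arc of $P_j$ has $u\notin F_j^-$ and $v\notin F_j^+$. So the non-splitting ones lie in $\Gamma_j$.

Call $P$ *quiet* if $|P_m|>2^{r-1}$ and no $P_j$ with $j\ge1$ has a splitting arc.

**Claim 5.5.** If $P$ is not quiet, some child has an anchored subpath with at most $2^{r-1}$ vertices.

*Proof.* If $|P_m|\le2^{r-1}$, take the last child. Otherwise let $u\to v$ be a splitting arc of $P_j$. The prefix of $P_{j-1}$ ending at $u$ is anchored for the high child of step $j$. The suffix starting at $v$ is anchored for the low child. These subpaths are disjoint, so one of them is short enough. ∎

**Claim 5.6.** If $P$ is quiet, then $S[P]\ge1$ for every group.

*Proof.* We may assume $t_q(P)<1$ and $\bar t_q(P)<1$. We show that each of the $N_1$ windows contributes $1/N_1$ to $S[P]$.

Fix a window $[j',j'+w)$. If $C_j[P]\ge1/8$ for one of its indices, we are done with this window. Otherwise, for each index $j$ in it:

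- $\pi_j>7/8$ at $\mathrm{first}(P_j)$, and $\pi_j<1/8$ at $\mathrm{last}(P_j)$;
- $P_j$ avoids $D_j$, and $\partial\pi_j(P_j)<1/8$.

The edge arcs of $P_{j+1}$ lie in $\Gamma_{j+1}$, under which $\pi_j$ is nearly closed with defect set $D_j$. So $\pi_j$ decreases by less than $1/8$ in total along $P_{j+1}$.

Let $P^\circ=P_{j'+w}$ and fix $v^*\in P^\circ$. Call $j$ *forward* if $\pi_j(v^*)\ge1/2$. We may assume that at least $q+1$ of the $2q+1$ indices are forward. Otherwise, the mirror argument applies to the remaining indices.

For forward $j$, let $I_j$ be the subpath from $\mathrm{last}(P^\circ)$ to $\mathrm{last}(P_{j+1})$. On $I_j$ we have $\pi_j\ge3/8$. In particular, $P_{j+1}$ ends strictly before $P_j$. So for every forward index $j$ except possibly the smallest, $P_j$ ends before $P$ does, and hence ends in $Y_j$. Choose $q$ such indices $j^{(0)}>\dots>j^{(q-1)}$.

Initially $t_0(I_{j^{(0)}})\ge1$. Suppose that $t_k(I_j)\ge1$ for $j=j^{(k)}$. Let $P'\supseteq I_j$ be the subpath from $\mathrm{last}(P^\circ)$ to $\mathrm{last}(P_j)$. It ends in $Y_j\subseteq Y_{j_1}$, and
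$$|P'|\le|P|-|P_m|+1\le2^{r-1}.$$
Consider the functions $\rho,\rho_j$ of stage $k$.

- If $(t_k-\rho)(P')\ge1/4$ or $(\rho-\rho_j)(P')\ge1/4$, then Lemma 5.2(2) gives $t_{k+1}(P')\ge1$. For $k<q-1$ we have $P'\subseteq I_{j^{(k+1)}}$, so the argument continues.
- Otherwise $\rho_j(I_j)>1/2$. Since $\pi_j\ge1/3$ on $I_j$, this gives $Z_k(I_j)>1/2$.

The first case cannot occur in all $q$ stages, because $t_q(P)<1$. So the second case occurs, and the window contributes $1/N_1$.

Finally, $I_j$ starts at $\mathrm{last}(P_{j'+w})$ and ends strictly before $\mathrm{last}(P_{j'})$. These stretches are disjoint for different windows, so the contributions add. ∎

*Proof of (I3).* The path $P$ itself is anchored for every child, and the children's weights sum to $1$. This proves the first assertion. It also shows that every child gives $P$ value at least $u=u_{r-1}(1-(1-\delta/2)^{i-1})$.

If $P$ is not quiet, Claim 5.5 provides a child of weight at least $\delta/2$ that gives value at least $u_{r-1}$. If $P$ is quiet, the side covers add at least $\delta$, by Claim 5.6. In both cases,
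$$C[P]\ge u+\tfrac\delta2(u_{r-1}-u)=u_{r-1}\big(1-(1-\delta/2)^i\big).$$
This proves (I3) and completes the proof of Lemma 5.1. ∎

## 6 Putting It All Together

**Theorem 6.1.** A $(1,\varepsilon n)$-approximation of $\mu(G)$ can be computed with high probability using $\widetilde O(n^{1-\gamma})$ row queries and $\widetilde O(n^{2-\gamma})$ time, where $\gamma=2^{-\Lambda^{O(1)}}$.

*Proof.* Start with $M=\emptyset$ and repeat the following $2K\Lambda$ times. Let $a$ and $b$ indicate the free vertices of $L$ and $R$, and compute $(C,H)=\mathrm{Cover}_{r^*}(a,b)$. Apply Proposition 3.2 to $M\cup H$ with $\eta=\varepsilon/(16K)$, and replace $M$ by the result. This graph has degree $O_\varepsilon(1)$, so each repetition uses $\Lambda^{O(1)}$ further levels.

Consider one repetition, and let $d=\mu(G)-|M|$. There are $d$ vertex-disjoint augmenting paths, and at most $2^{-r^*}n$ of them have more than $2^{r^*}$ vertices. Summing $C[P]$ over the others gives
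$$\tfrac12\big(d-2^{-r^*}n\big)\le\|C\|\le K\,\mathrm{opt}_H(a,b)+e_{r^*}n.$$
Let $W$ be a minimum vertex cover of $M\cup H$. The indicator of $(L\setminus W)\cup(R\cap W)$ is closed under $H$ and has cost $|W|-|M|$. So König's theorem gives $\mathrm{opt}_H\le\mu(M\cup H)-|M|$. The new deficiency is therefore at most
$$d-\frac{d-2^{-r^*}n-2e_{r^*}n}{2K}+\eta n.$$
We have $e_{r^*}=2^{-\Lambda^2+O(\Lambda\log\Lambda)}$. Hence the final deficiency is at most
$$\big(e^{-\Lambda}+2^{-r^*}+2e_{r^*}+2K\eta\big)n\le\varepsilon n/2.$$
Estimate $|M|$ by sampling, and subtract $\varepsilon n/4$.

The largest level used is $\ell_{\max}=\Lambda^{O(1)}$. Set $\gamma=B^{-\ell_{\max}}/2=2^{-\Lambda^{O(1)}}$, so that $Q_{\ell_{\max}}=\sqrt n$. The total time is $\widetilde O(n^{2-\gamma})$. As each row query was charged $n$, the query bound follows. Taking the median of $O(\log n)$ runs gives high probability. ∎

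*Proof of Theorem 1.1.* The matrix statement follows from Theorem 6.1, after halving $\gamma$ to absorb logarithms.

For the list statement, let $\gamma$ be the exponent of Theorem 6.1 for accuracy $\varepsilon^2$. Read up to $n^{2-\gamma/2}$ edges. If this exhausts the graph, run $O(1/\varepsilon)$ phases of Hopcroft–Karp [HK73]. Otherwise $\mu=\mu(G)\ge n^{1-\gamma/2}$, since $|E|\le n\mu$.

We then use random vertex contraction [AKL16]. For each power of two $s\in[n^{1-\gamma/2},2n]$, let $k=\lceil s/\varepsilon\rceil$. Partition each side randomly into $k$ nearly equal parts, using singletons if the side has fewer than $k$ vertices. Contract the parts to obtain $G_s$. Always $\mu(G_s)\le\mu$.

If $\mu\le s<2\mu$, each edge of a fixed maximum matching shares a part with another of its edges with probability at most $2\mu/k\le2\varepsilon$. So $\mu(G_s)\ge(1-4\varepsilon)\mu$ with probability at least $1/2$. For this $s$, Theorem 6.1 estimates $\mu(G_s)$ within $2\varepsilon^2k=O(\varepsilon\mu)$.

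The graph $G_s$ has $n_s=\Omega(n^{1-\gamma/2})$ vertices, and a row query to it takes $O(n^2/n_s)$ time. Each estimate thus takes $\widetilde O(n^2/n_s^\gamma)=\widetilde O(n^{2-\gamma/2})$ time. Repeat $O(\log n)$ times for each $s$ and return the largest estimate. Rescaling $\varepsilon$ and $\gamma$ finishes the proof. ∎

*Proof of Corollary 1.2.* As in [BR24], pass to empirical distributions, here on $n'=O(n/\varepsilon^2)$ samples each. With probability $0.99$, both are within total variation distance $\varepsilon$ of the originals. This changes the transport cost by at most $2\varepsilon$. The empirical cost equals $1-\mathrm{OPT}/n'$, where $\mathrm{OPT}$ is the maximum weight of a matching under the weights $1-\text{cost}$.

Multiply the weights by $k=\lceil1/\varepsilon\rceil$ and round them down to integers $w_{uv}$. By the unfolding theorem of [KLST01], the maximum weight is now the matching number of the following bipartite graph. It has vertices $(u,i)$ for $1\le i\le k$, and $(u,i)$ is adjacent to $(v,j)$ exactly when $i+j=w_{uv}+1$. Theorem 6.1 estimates this number within $2\varepsilon kn'$. This gives the transport cost within $O(\varepsilon)$, and we rescale $\varepsilon$. ∎
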